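\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage{hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}

\numberwithin{equation}{section}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\def\bR {\mathbb{R}}
\def\bZ {\mathbb{Z}}
\def\cB {\mathcal{B}}
\def\grad {{\nabla}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}

\title[Calabi--Yau conjecture and a half-space theorem]{The Calabi--Yau Conjecture and a Half-Space Theorem for Linearly Acyclic Minimal Hypersurfaces up to $\bR^7$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
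A hypersurface is linearly acyclic if its cycles can be filled by chains of comparable diameter. Every minimal disk in $\bR^3$ has this property. Let $3\leq n\leq 6$. We prove that a complete embedded minimal hypersurface in $\bR^{n+1}$ that is linearly acyclic at infinity is proper, provided that its curvature grows at most like a small power of the distance to the origin. With no assumption on curvature or volume, we also prove a local curvature estimate of one-sided type, and we show that hyperplanes are the only linearly acyclic, properly embedded minimal hypersurfaces in a half-space.
\end{abstract}
\maketitle

\section{Introduction}
Calabi \cite{Ca} conjectured that complete minimal hypersurfaces of Euclidean space are unbounded. For embeddings, the problem is usually posed in the following stronger form.
\begin{con}\label{con:1}
A complete embedded minimal hypersurface $\Sigma^n\subset\bR^{n+1}$ is proper.
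\end{con}
Nadirashvili's bounded minimal disk \cite{Na} shows that embeddedness matters. Colding and Minicozzi \cite{CM08} proved Conjecture~\ref{con:1} for surfaces of finite topology. A central tool is their one-sided curvature estimate \cite{CM04}, which is a local counterpart of the half-space theorem of Hoffman and Meeks \cite{HM}.

For $n\geq3$ the half-space theorem fails, since the catenoid lies in a slab. Aryan and McWeeney \cite{AM1} disproved Conjecture~\ref{con:1} in these dimensions with an infinite stack of sheets joined by small necks. The positive results closest to ours concern $\bR^4$. Aryan, McWeeney and Tinaglia \cite{AMT} proved properness there when the curvature is bounded and the second Betti number is finite. Aryan and McWeeney \cite{AM2} then proved flatness when $H_2=0$, either in a half-space under a curvature bound or in a slab under properness. These proofs use a logarithmic capacity estimate that is special to $n=3$. It is pointed out in \cite{AM2} that higher dimensions require control of further homology groups, and the cases of higher dimension and of unbounded curvature are left open there.

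We treat both cases under one topological condition. Throughout, embedded means injectively immersed, and homology has coefficients in $\bZ_2$. For $p\in\Sigma$, let $\Sigma_{p,r}$ be the component of $\Sigma\cap B_r(p)$ containing $p$, and let $\cB_r(p)$ be the intrinsic ball.

\begin{defn}\label{def:acyclic}
Let $\Lambda\geq1$ and let $U\subset\bR^{n+1}$ be open. We say that $\Sigma^n$ is \emph{$\Lambda$-acyclic in $U$} if the maps
\begin{align*}
 H_k(\Sigma_{p,r})\rightarrow H_k(\Sigma_{p,\Lambda r}),\qquad 1\leq k\leq n-1,
\end{align*}
vanish whenever $p\in\Sigma$ and $B_{\Lambda r}(p)\subset U$. It is \emph{intrinsically} $\Lambda$-acyclic in $U$ if the same holds for the maps $H_k(\cB_r(p))\to H_k(\cB_{\Lambda r}(p))$. In either case we say \emph{at infinity} when $U$ is the complement of a compact set.
\end{defn}

This is a homological form of linear local contractibility \cite{Se}, with no condition in degree $k=0$. In particular, it does not prevent sheets from spiraling or accumulating. By the convex hull property, a minimal surface in $\bR^3$ is $1$-acyclic if it is simply connected. The condition is thus a version, in every dimension, of the hypothesis that $\Sigma$ is a disk. It holds for the product of a minimal disk, such as the helicoid, with $\bR^{n-2}$. It holds at infinity when $\Sigma$ is complete and $|x||A_\Sigma|$ is bounded. The intrinsic condition holds when $\Sigma$ is complete, simply connected and free of conjugate points.

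\begin{mainthm}\label{thm:CY}
For $3\leq n\leq6$ and $\Lambda\geq1$ there is $\alpha=\alpha(n,\Lambda)>0$ with the following property. Let $\Sigma^n\subset\bR^{n+1}$ be a connected, complete, embedded minimal hypersurface that is $\Lambda$-acyclic at infinity, or intrinsically $\Lambda$-acyclic at infinity. If
\begin{align}\label{eq:growth}
 \sup_{x\in\Sigma}\,(1+|x|)^{-\alpha}|A_\Sigma|(x)<\infty,
\end{align}
then $\Sigma$ is proper.
\end{mainthm}

The next two theorems assume nothing about curvature or volume. Write $h=x_{n+1}$, and let $D_r$ denote the disk of radius $r$ in $\{h=0\}$.

\begin{mainthm}\label{thm:estimate}
For $3\leq n\leq6$ and $\Lambda\geq1$ there are $C,\eps>0$ such that the following hold.
\begin{enumerate}[(i)]
\item Let $\Sigma$ be minimal, properly embedded and $\Lambda$-acyclic in $B_r(p)$, where $p\in\Sigma$. If $p$ lies on the boundary of an open ball of radius $r$ that is disjoint from $\Sigma$, then $|A_\Sigma|\leq C/r$ on $\cB_{r/C}(p)$.
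\item Let $\Sigma$ be minimal, properly embedded and $\Lambda$-acyclic in $B_{2r}$. If $\Sigma\subset\{h\geq0\}$ and $\Sigma$ meets $B_{\eps r}$, then the lowest points of $\Sigma$ over $D_r$ form a smooth graph over $D_r$, with slope at most $1$ and $|A_\Sigma|\leq C/r$.
\end{enumerate}
\end{mainthm}

\begin{mainthm}\label{thm:half}
Let $3\leq n\leq6$ and let $\Sigma^n\subset\bR^{n+1}$ be a connected, properly embedded minimal hypersurface. Assume that $\Sigma$ is $\Lambda$-acyclic at infinity for some $\Lambda$, and that $b=\dim H_{n-1}(\Sigma)<\infty$. Suppose that one end of $\Sigma$ lies in a half-space, or that $\Sigma$ is disjoint from another properly embedded minimal hypersurface. Then $\Sigma$ has finite total curvature. It is a hyperplane if $b=0$ and a catenoid if $b=1$.
\end{mainthm}

If $\Sigma$ is $\Lambda$-acyclic in all of $\bR^{n+1}$, then $b=0$, so Theorem~\ref{thm:half} gives the half-space theorem stated in the abstract. The statement about finite total curvature is in the spirit of Collin's theorem \cite{Co}. In $\bR^4$ it was obtained in \cite{AM2} for hypersurfaces of bounded curvature in a slab, with no condition on $H_1$.

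Finite topology alone is not enough for these two theorems. Let $\mathcal C^{k+1}$ be the catenoid of dimension $k+1$. The product $\mathcal C^{k+1}\times\bR^{n-k-1}$ has reduced homology only in degree $k$, and it violates the conclusion of Theorem~\ref{thm:estimate} for every $1\leq k\leq n-1$. For $2\leq k\leq n-2$ it lies in a slab and has infinite total curvature.

We note three limits of these results. First, we are not able to remove \eqref{eq:growth}, and $\alpha$ is not explicit. The reason is that Theorem~\ref{thm:estimate} controls the lowest sheet, while the estimate of \cite{CM04} controls every sheet near the plane. Second, we do not know whether finite topology and bounded curvature imply properness for $4\leq n\leq6$. Third, for $n=3$ Theorem~\ref{thm:CY} does not contain the theorem of \cite{AMT}. It allows unbounded curvature but restricts $H_1$, which is the trade anticipated in that paper. The upper bound on $n$ comes from the stable Bernstein theorem, whose case $n=6$ is the recent preprint \cite{HLW}.

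\subsection{Proof Sketch}
All three theorems rest on Proposition~\ref{prop:extend}. Suppose that $\Sigma$ contains a small graphical patch, together with the vertices of a fine, nearly horizontal grid that extends far beyond the patch. Suppose also that adjacent vertices are joined by small paths in $\Sigma$. We fill in the cells of the grid one dimension at a time, as is standard for locally contractible spaces \cite{Pe}. The resulting $n$-chain has degree one, so it traps an entire component of $\Sigma$ in a thin slab, and this component has a single sheet over the patch. White's theorem on area blow-up \cite{Wh} and Allard's theorem \cite{Al} then show that the whole component is a graph. If the patch was chosen as large as possible, this is a contradiction.

For Theorem~\ref{thm:CY} we begin as in \cite{AM1,AMT}. A nonproper $\Sigma$ accumulates on a hyperplane, and below its steep points it is a union of graphs. If the depth of such a graph nearly stops growing over a range of scales, then the graph carries a grid. The depth therefore grows like a power of the radius. Since the limit plane bounds the depth, the curvature at the lowest steep points must violate \eqref{eq:growth}.

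For Theorem~\ref{thm:estimate} no graphs are available in advance. We take as vertices the points at which paraboloids touch $\Sigma$ from below, as in Savin's work \cite{Sa}. Adjacent vertices are shown to be locally connected by a stable barrier of Meeks--Yau type \cite{MY}. Theorem~\ref{thm:half} follows by applying Theorem~\ref{thm:estimate} along each end.

\section{Extending a Graphical Patch}\label{sec:extend}
Constants depend only on $n$ and $\Lambda$ unless stated otherwise. We write points as $x=(y,h)$, set $\pi(x)=y$, and identify $\bR^n$ with $P=\{h=0\}$. For $p\in\Sigma$ define
\begin{align*}
 \sigma(p)=\sup\{s>0:\ \cB_s(p)\text{ has compact closure in }\Sigma\text{ and }|A_\Sigma|\leq1/s\text{ on }\cB_s(p)\}.
\end{align*}
Then $\sigma(q)\geq\sigma(p)-\dist_\Sigma(p,q)$. There is a universal $a\in(0,1)$ such that, if $\sigma(p)\geq s$ and $T_p\Sigma$ has slope at most $1$, then $\cB_{s/2}(p)$ contains a graph over $D_{as}(\pi p)$ through $p$, with slope at most $2$. We call it the \emph{patch of scale $s$ at $p$}. Any graph over a disk that is an open subset of $\Sigma$ is a connected component of the part of $\Sigma$ over that disk.

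A relatively closed subset $Z$ of an open set $U\subset\bR^{n+1}$ is an \emph{$(n,0)$-set} if $\tr_nD^2f\leq0$ at every local maximum of $f|_Z$, for all $f\in C^2(U)$. Here $\tr_n$ is the sum of the $n$ smallest eigenvalues. We use two theorems of White \cite[\S\S2--4 and \S7]{Wh}.
\begin{enumerate}[(W1)]
\item Let $M_i$ be properly embedded minimal hypersurfaces in open sets that exhaust $U$. Then every local Hausdorff limit of the $M_i$ is an $(n,0)$-set in $U$. So is the set of points that have no neighborhood in which the areas of the $M_i$ are bounded.
\item If $Z\subset\{h\geq0\}$ is an $(n,0)$-set in $U$, then $Z\cap P$ is open in $P\cap U$.
\end{enumerate}
We also use the stable Bernstein theorem: a connected, complete, two-sided stable minimal hypersurface immersed in $\bR^{n+1}$, $n\leq6$, is a hyperplane. This is proved in \cite{CL,CLMS,Ma,HLW} for $n=3,4,5,6$ respectively. By the usual blow-up argument, two-sided stable minimal hypersurfaces in these dimensions satisfy $|A|\leq C/\dist(\cdot,\partial)$.

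In this section $N_r(p)$ stands for $\Sigma_{p,r}$ or for $\cB_r(p)$, according to the version of Definition~\ref{def:acyclic} being used. In both cases $N_r(p)$ is a connected subset of $B_r(p)$, and
\begin{align}\label{eq:triangle}
 q\in N_r(p)\quad\Longrightarrow\quad N_s(q)\subset N_{r+s}(p).
\end{align}
Let $Q=[-5,5]^n\subset P$. A \emph{net of size $\eps$} in $\Sigma$ consists of a subdivision of $Q$ into equal cubes of side at most $\eps$, and of points $p_\xi\in\Sigma$ indexed by its vertices, such that
\begin{align*}
 |p_\xi-\xi|\leq\eps,\qquad p_{\xi'}\in N_\eps(p_\xi)\quad\text{whenever $\xi,\xi'$ are adjacent.}
\end{align*}
The next two statements require neither completeness nor properness.

\begin{lem}\label{lem:fill}
There is $C$ such that the following holds. Let $\Sigma$ be $\Lambda$-acyclic in $B_{20}$ and carry a net of size $\eps\leq1/C$. Then $\Sigma\cap(D_4\times\bR)$ has a component $\Omega$ that meets $\pi^{-1}(0)$, has compact closure in $\Sigma$, and satisfies
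\begin{align}\label{eq:trapped}
 \Omega\subset\bigcup_\xi N_{C\eps}(p_\xi).
\end{align}
\end{lem}

\begin{proof}
We construct a chain map $F$ from the cellular chains of $Q$ to the singular chains of $\Sigma$ such that
\begin{align}\label{eq:carrier}
 \spt F(e)\subset N_{C_k\eps}(p_\xi)\quad\text{for every $k$-cell $e$ and every vertex $\xi$ of $e$.}
\end{align}
Send $\xi$ to $p_\xi$, and send an edge $[\xi,\xi']$ to a path from $p_\xi$ to $p_{\xi'}$ in $N_\eps(p_\xi)$. Then \eqref{eq:carrier} holds with $C_0=C_1=2$. Let $e$ be a $k$-cell with $2\leq k\leq n$, and fix a vertex $\xi$ of $e$. Any two vertices of $e$ are joined by at most $n$ edges. By \eqref{eq:triangle}, the $(k-1)$-cycle $F(\partial e)$ lies in $N_{(C_{k-1}+n)\eps}(p_\xi)$. It therefore bounds a chain $F(e)$ in $N_{\Lambda(C_{k-1}+n)\eps}(p_\xi)$. This gives \eqref{eq:carrier} with $C_k=\Lambda(C_{k-1}+n)+n$.

Let $c=F(Q)$. For small $\eps$, the support of $\partial c$ does not meet $D_4\times\bR$. The chain map $\pi_\#F$ and the inclusion of cellular chains into the singular chains of $\bR^n$ are both carried by the convex sets $\{\dist(\cdot,e)\leq(C_n+1)\eps\}$. Hence they are chain homotopic within these sets, and $\pi_\#c$ represents the generator of $H_n(\bR^n,\bR^n\setminus\{0\})$. It follows that $c$ is nonzero in $H_n(\Sigma,\Sigma\setminus\Phi)$, where $\Phi=\Sigma\cap\pi^{-1}(0)$.

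Since $\Phi$ is closed in the $n$-manifold $\Sigma$, a class in this group is determined by its local degrees at the points of $\Phi$ \cite[Theorem~VI.7.8]{Br}. So $c$ has nonzero local degree at some $q\in\Phi$. The local degree is locally constant off $\spt\partial c$ and vanishes off $\spt c$. The component $\Omega$ containing $q$ is therefore contained in the compact set $\spt c$.
\end{proof}

\begin{prop}\label{prop:extend}
Fix $\beta\in(0,1)$. Let $\Sigma_i$ be embedded minimal hypersurfaces that are $\Lambda$-acyclic in $B_{20}$ and carry nets of size $\eps_i\to0$. Suppose that $\Sigma_i$ contains a graph $G_i$ over $D_\beta$ with slope at most $2$, and that $p_\xi\in G_i$ for all vertices $\xi\in D_{\beta/2}$. Let $x_i$ be the point of $G_i$ over $0$. Then $\sigma(x_i)\geq2$ for all large $i$.
\end{prop}

\begin{proof}
Let $\Omega_i$ be given by Lemma~\ref{lem:fill}. It is properly embedded in $D_4\times\bR$, and $\sup_{\Omega_i}|h|\to0$. Let $i$ be large. If $N_{C\eps_i}(p_\xi)$ has a point over $D_{\beta/4}$, then $\xi\in D_{\beta/2}$. In that case $N_{C\eps_i}(p_\xi)$ is a connected set over $D_\beta$ that meets $G_i$, so it lies in $G_i$. By \eqref{eq:trapped}, the part of $\Omega_i$ over $D_{\beta/4}$ is contained in $G_i$. Since $\Omega_i$ meets $\pi^{-1}(0)$, we conclude that $G_i\subset\Omega_i$ and that the two coincide over $D_{\beta/4}$.

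The area blow-up set of the $\Omega_i$ is contained in $D_4$ and misses $D_{\beta/4}$. By (W1) and (W2) it is empty. Every subsequence of the $\Omega_i$ therefore has a varifold limit, which is stationary and supported in $D_4$. By the constancy theorem \cite[\S41]{Si}, this limit is a constant multiple of $D_4$. The multiple is one, because $\Omega_i$ is a single minimal graph over $D_{\beta/4}$. By Allard's theorem \cite{Al}, the part of $\Omega_i$ over $D_3$ is a graph converging smoothly to $D_3$. The claim follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:CY}}
The first lemma is \cite[Lemma~2.11]{AM1}, under a local curvature bound.

\begin{lem}\label{lem:lamination}
Let $\Sigma$ be a connected, complete, embedded minimal hypersurface whose curvature is bounded on bounded sets. If $\Sigma$ is not proper, then after a rigid motion it is properly embedded in $\{0<h<H\}$ for some $H\in(0,\infty]$, and $P\subset\overline\Sigma$.
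\end{lem}

\begin{proof}
The closure $\overline\Sigma$ is a minimal lamination \cite[Appendix~B]{CM04}, \cite[Lemma~1.1]{MR}. The limits of sequences that diverge in $\Sigma$ form a nonempty closed union of limit leaves. These leaves are complete and have stable two-sided covers \cite{MPR}, so they are parallel hyperplanes. Since $\Sigma$ is not a hyperplane, it lies in one component of their complement, and it is proper there.
\end{proof}

The next lemma is a local form of \cite[Lemma~2.2]{AMT}, which rests on \cite[Lemma~1.4]{MR}. We include a direct proof.

\begin{lem}\label{lem:graph}
Let $\Sigma$ be as in the conclusion of Lemma~\ref{lem:lamination}. Let $D$ be an open disk in $P$, or $P$ itself, and let $\tau\in(0,H)$ be a regular value of $h$. Assume that $|\grad_\Sigma h|<1/2$ at every point over $D$ with $h\leq\tau$. Let $V$ be a component of $\Sigma\cap\{h<\tau\}\cap\pi^{-1}(D)$. Then there is a $1$-Lipschitz function $g:D\to[0,\tau]$ such that $V$ is the graph of $\tau-g$ over $\{g>0\}$.
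\end{lem}

\begin{proof}
Near each point over $D$ with $h\leq\tau$, the hypersurface is a graph with slope less than $1$. The set $\Gamma=D\cap\pi(\Sigma\cap\{h=\tau\})$ is a smooth hypersurface, closed in $D$ and co-oriented by the direction in which $h$ increases. As $D$ is simply connected, there is a locally constant function $k:D\setminus\Gamma\to\bZ$ that increases by one across $\Gamma$ in this direction. For $p\in V$ with $\pi p\notin\Gamma$, set
\begin{align*}
 I(p)=k(\pi p)+\#\{q\in\Sigma:\ \pi q=\pi p,\ h(p)<h(q)<\tau\}.
\end{align*}
The count is finite by properness. It changes only when $\pi p$ crosses $\Gamma$, and then its jump cancels that of $k$. Thus $I$ extends to a locally constant function on $V$, and so it is constant. But $I$ takes different values at different points of a vertical line. Hence $\pi|_V$ is injective away from $\pi^{-1}(\Gamma)$. Being a local diffeomorphism, it is injective everywhere.

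Let $g=\tau-h\circ(\pi|_V)^{-1}$ on $\pi(V)$ and $g=0$ elsewhere. By completeness, the lift of a segment in $D$ that starts in $\pi(V)$ can be continued in $V$ until it reaches height $\tau$. Together with the slope bound, this shows that $g$ is $1$-Lipschitz.
\end{proof}

We now show that such a graph is regular on a large scale near any point of almost maximal depth.

\begin{lem}\label{lem:deep}
There are $\eps_0,c_0\in(0,1)$ such that the following holds. Let $\Sigma$ be a complete embedded minimal hypersurface, let $m>0$ and $\tau\in\bR$, and let $g:D_r(y_0)\to[0,m]$ be $1$-Lipschitz with
\begin{align*}
 g(y_0)\geq(1-\eps_0)m.
\end{align*}
Suppose that the graph of $\tau-g$ over $\{g>0\}$ is an open subset of $\Sigma$, and let $x$ be its point over $y_0$. If $\Sigma$ is $\Lambda$-acyclic in $B_r(x)$, in either sense, then $\sigma(x)\geq c_0r$.
\end{lem}

\begin{proof}
Suppose not. After translating and rescaling, we have a sequence with $y_0=0$, $\tau_i=m_i$, $\sigma(x_i)=1$, $r_i\to\infty$ and $g_i(0)/m_i\to1$. The numbers $m_i$ are bounded. Otherwise $g_i$ would be positive on arbitrarily large disks around $0$, and interior estimates for minimal graphs would give $\sigma(x_i)>1$. In particular $x_i\to0$.

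On $\{g_i>0\}$ the function $g_i$ solves the uniformly elliptic equation $\operatorname{div}(b_i\grad g_i)=0$, where $b_i=(1+|\grad g_i|^2)^{-1/2}$. It is therefore a subsolution on the whole disk. Thus $w_i=1-g_i/m_i$ is a supersolution with $0\leq w_i\leq1$ and $w_i(0)\to0$. The weak Harnack inequality \cite[Theorem~8.18]{GT} gives $w_i\to0$ in $L^1_{\mathrm{loc}}(\bR^n)$. Testing the inequality with $(w_i+t)^{-1/2}\phi^2$ and letting $t\downarrow0$ gives
\begin{align*}
 \int\phi^2|\grad w_i|^2\leq C\int w_i^{1/2}|\grad\phi|^2\rightarrow0
\end{align*}
for every cutoff function $\phi$.

Let $G_i$ be the patch of scale $1$ at $x_i$, and let $O_i$ be the component of $\{g_i>0\}\cap D_a$ containing $0$. Over $O_i$, the graph of $\tau_i-g_i$ lies in $G_i$. Let $w_i'=w_i$ on $O_i$ and $w_i'=1$ on $D_a\setminus O_i$. This is again a supersolution, so $w_i'\to0$ in $L^1_{\mathrm{loc}}(D_a)$.

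Subdivide $Q$ into cubes of a small side $\eta$, with vertices $\xi$ and edges $e$. For $z\in[0,\eta]^n$ put
\begin{align*}
 J_i(z)=\sum_\xi w_i(\xi+z)+\sum_{\xi\in D_{a/2}}w_i'(\xi+z)+\sum_e\int_{e+z}|\partial_ew_i|.
\end{align*}
By Fubini's theorem $\int J_i(z)\,dz\to0$, so for large $i$ there is $z_i$ with $J_i(z_i)<\eta$. Then $w_i<\eta$ on all the edges $e+z_i$, and $\xi+z_i\in O_i$ for $\xi\in D_{a/2}$. Let $p_\xi$ be the point of the graph over $\xi+z_i$. Its height is at most $m_i\eta$, and the edges lift to paths of length less than $2\eta$. So the $p_\xi$ form a net of size $O(\eta)$, for either meaning of $N_r$, and $p_\xi\in G_i$ for $\xi\in D_{a/2}$. Letting $\eta\to0$ slowly, we obtain $\sigma(x_i)\geq2$ from Proposition~\ref{prop:extend}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CY}]
Fix $K>1$ with $ac_0(K-1)>2$, and set
\begin{align*}
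 \gamma=\frac{\log(1+\eps_0)}{\log K},\qquad \alpha=\frac\gamma2.
\end{align*}
Suppose that $\Sigma$ is not proper, and position it as in Lemma~\ref{lem:lamination}. Then $h$ is a positive harmonic function on $\Sigma$. Let $H_0=\min\{1,H/2\}$ and consider the set of steep points
\begin{align*}
 S=\{p\in\Sigma:\ h(p)\leq H_0,\ |\grad_\Sigma h|(p)\geq1/2\}.
\end{align*}

\emph{Case 1: $S$ is disjoint from $\{h\leq\tau\}$ for some $\tau\in(0,H_0)$.} We may assume that $\tau$ is a regular value. Since $P\subset\overline\Sigma$, there are points $p_j\in\Sigma$ over the origin with $h(p_j)\to0$. By Lemma~\ref{lem:graph}, the component of $\{h<\tau\}$ containing $p_j$ is the graph of $\tau-g_j$ over $\{g_j>0\}$. The function $g_j$ has a zero, since otherwise $\Sigma$ would be an entire graph and hence proper. Let $y_j$ be a zero nearest to the origin, let $R_j=|y_j|$, and let $q_j=(y_j,\tau)\in\Sigma$. As $\dist_\Sigma(p_j,q_j)\leq2R_j$, the Harnack inequality for $h$ and the local curvature bound force $R_j\to\infty$.

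Let $\theta=c_0/16$ and let $x_j$ be the point of the graph over $(1-\theta)y_j$. The Harnack inequality for $\tau-g_j$ on $D_{R_j}$ gives $h(x_j)\leq Ch(p_j)\to0$. For large $j$, Lemma~\ref{lem:deep} therefore applies at $x_j$ with $m=\tau$ and $r=R_j/4$. It gives
\begin{align*}
 \sigma(x_j)\geq c_0R_j/4=4\theta R_j\geq2\dist_\Sigma(x_j,q_j).
\end{align*}
The scale-invariant Harnack inequality on $\cB_{4\theta R_j}(x_j)$ now yields $\tau=h(q_j)\leq Ch(x_j)\to0$, which is absurd.

\emph{Case 2: $\inf_Sh=0$.} Let $q\in S$ and $s=\sigma(q)$. We have $|\grad_\Sigma^2h|\leq1/s$ on $\cB_s(q)$. Following the geodesic from $q$ in the direction $-\grad_\Sigma h$ for length $s/4$, we reach a point $q'$ with
\begin{align}\label{eq:descent}
 0<h(q')\leq h(q)-s/16.
\end{align}
By \eqref{eq:growth}, there is a constant $c_\Sigma>0$ such that
\begin{align}\label{eq:lower}
 c_\Sigma(1+|q|)^{-\alpha}\leq\sigma(q)\leq16h(q)\qquad\text{for all }q\in S.
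\end{align}
In particular $S$ meets each closed ball in a compact set.

For small $\delta>0$, let $q=q_\delta$ minimize $h+\delta|y|$ on $S$, and put $R=|\pi q|$ and $s=\sigma(q)$. The minimum value tends to $0$ with $\delta$. Hence $\delta R\leq1$ and $h(q)\to0$, and \eqref{eq:lower} gives $s\to0$ and $R\to\infty$. By minimality of $q$,
\begin{align*}
 h(x)\geq h(q)-|\pi x-\pi q|/R\qquad\text{for all }x\in S.
\end{align*}
Set $r=sR/64$, so that $r=o(R)$. Choose a regular value $\tau$ with
\begin{align*}
 h(q)-s/32<\tau<h(q)-s/64.
\end{align*}
No point of $S$ over $D_r(\pi q)$ has $h\leq\tau$, so Lemma~\ref{lem:graph} applies over $D_\rho(\pi q)$ for each $\rho\leq r$. For $s\leq\rho\leq r$, let $V_\rho$ be the component of $\{h<\tau\}$ over $D_\rho(\pi q)$ that contains $q'$, and set
\begin{align*}
 m(\rho)=\sup_{V_\rho}(\tau-h).
\end{align*}
Then $m(\rho)\leq1$, and $m(s)\geq s/32$ by \eqref{eq:descent}. We claim that, for small $\delta$,
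\begin{align}\label{eq:depth}
 m(K\rho)\geq(1+\eps_0)\,m(\rho)\qquad\text{whenever }s\leq\rho\leq r/K.
\end{align}

If \eqref{eq:depth} fails, there is $x\in V_\rho$ with $\tau-h(x)\geq(1-\eps_0)m(K\rho)$. Since $r=o(R)$ and $R\to\infty$, the hypersurface is $\Lambda$-acyclic in $B_{(K-1)\rho}(x)$. Apply Lemma~\ref{lem:deep} to the function that defines $V_{K\rho}$, restricted to $D_{(K-1)\rho}(\pi x)$. We obtain
\begin{align*}
 \sigma(x)\geq s':=c_0(K-1)\rho.
\end{align*}
As $as'>2\rho$, the patch of scale $s'$ at $x$ is a graph over a disk containing $D_\rho(\pi q)$. It therefore contains the union of $V_\rho$ with the geodesic from $q'$ to $q$, which is a connected set over $D_\rho(\pi q)$. So $q\in\cB_{s'/2}(x)$ and $\sigma(q)\geq s'/2>\rho\geq s$. This contradicts the definition of $s$ and proves \eqref{eq:depth}.

Iterating \eqref{eq:depth} from $\rho=s$ up to $r=sR/64$ and using \eqref{eq:lower}, we find
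\begin{align*}
 1\geq m(r)\geq c\,sR^\gamma\geq c\,c_\Sigma(2+R)^{-\alpha}R^{2\alpha}.
\end{align*}
This is false for large $R$. Hence $\Sigma$ is proper.
\end{proof}

\section{Proof of Theorem~\ref{thm:estimate}}
From now on we use only the extrinsic version of Definition~\ref{def:acyclic}. We say that a point $z$ of a set $M$ is \emph{$\kappa$-supported in $M$} if
\begin{align*}
 h(x)\geq h(z)-\kappa|\pi x-\pi z|\qquad\text{for all }x\in M.
\end{align*}
The first four lemmas of this section involve no topological assumption.

\begin{lem}\label{lem:below}
There is $\kappa_0\in(0,1/2)$ such that the following holds. Let $M$ be minimal and properly embedded in $B_{4r}(z)$, and let $z\in M$ be $\kappa_0$-supported in $M$. Let $T$ be a $\kappa_0$-Lipschitz graph over $D_{3r}(\pi z)$ that passes through or below $z$, and assume that $T\cap M$ is open in $M$. Then no point of $M$ over $D_r(\pi z)$ lies strictly below $T$.
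\end{lem}

\begin{proof}
Take $z=0$ and let $M^-$ be the part of $M$ over $D_{3r}$ that lies strictly below $T$. On $M^-$ we have $|h|\leq\kappa_0|y|$. The set $M^-$ is properly embedded in $D_{3r}\times\bR$ and does not contain $0$. If it has a point over $D_r$, then $t=\inf_{M^-}|y|$ lies in $(0,r)$. Were this possible for a sequence $\kappa_0\to0$, the sets $t^{-1}M^-$ would subconverge in $D_3\times\bR$ to an $(n,0)$-set contained in $D_3$. This set would meet $\partial D_1$ and miss $D_1$, contrary to (W2).
\end{proof}

\begin{lem}\label{lem:separate}
Let $R_i\to\infty$ and $\rho_i=\sqrt{R_i}$. Let $M_i$ and $M_i'$ be disjoint, connected, properly embedded minimal hypersurfaces in $B_{R_i}$, and let $p_i\in M_i\cap\overline B_1$ and $q_i\in M_i'\cap\overline B_1$. Then, along a subsequence, there are connected, properly embedded minimal hypersurfaces $T_i$ in $B_{\rho_i}$ such that:
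\begin{enumerate}[(a)]
\item $T_i$ is disjoint from $M_i\cup M_i'$, or it is contained in $M_i$ or in $M_i'$;
\item every path from $p_i$ to $q_i$ in $B_{\rho_i}$ meets $T_i$;
\item $T_i$ converges smoothly, with multiplicity one, to a hyperplane.
\end{enumerate}
\end{lem}

\begin{proof}
We drop the index $i$. Let $W$ be the component of $B_R\setminus M$ that does not contain $M'$, and define $W'$ symmetrically. Their closures are disjoint in $B_R$. Let $E$ minimize perimeter in $B_{3R/4}$ among sets with $W\subset E\subset B_R\setminus W'$ that agree with $W$ outside $B_{R/2}$.

The constraints are locally inactive. Indeed, $W$ minimizes perimeter in a sufficiently small ball around any point of $M$. If $F$ is a compact variation of $E$ in such a ball, then $F\cup W$ is admissible, and in that ball
\begin{align*}
 \operatorname{Per}(E)\leq\operatorname{Per}(F\cup W)\leq\operatorname{Per}(F)+\operatorname{Per}(W)-\operatorname{Per}(F\cap W)\leq\operatorname{Per}(F).
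\end{align*}
The same reasoning applies along $M'$. Since $n\leq6$, the boundary $\partial E$ is therefore a smooth minimal hypersurface in $B_{R/2}$. By the strong maximum principle each of its components satisfies (a). Each component can be varied to at least one side. It is therefore stable, as first Dirichlet eigenfunctions do not change sign. Hence $|A_{\partial E}|\leq C/R$ in $B_{R/4}$.

If $p$ or $q$ lies on $\partial E$, let $T$ be the component of $\partial E\cap B_\rho$ through that point. Otherwise $p$ is interior to $E$ and $q$ is exterior to it. Then some component $T$ of $\partial E\cap B_\rho$ has odd intersection number with paths from $p$ to $q$. In both cases (b) holds, so $T$ meets $\overline B_1$. The curvature bound shows that $T$ is a graph over a hyperplane with slope at most $C\rho/R$, which gives (c).
\end{proof}

\begin{lem}\label{lem:connect}
There are $\kappa_1>0$ and $L>1$ such that the following holds. Let $M$ be minimal and properly embedded in $B_{Ls}(p)$. If $p,q\in M$ are $\kappa_1$-supported in $M$ and $|p-q|\leq s$, then $p$ and $q$ lie in the same component of $M$.
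\end{lem}

\begin{proof}
Otherwise there are counterexamples with $s=1$, $p_i=0$, $\kappa_1\to0$ and $L\to\infty$. Let $M_i$ and $M_i'$ be the components containing $p_i$ and $q_i$, and let $T_i\to P'$ be given by Lemma~\ref{lem:separate}.

The hyperplane $P'$ is horizontal. This is clear if $T_i\subset M_i\cup M_i'$ for infinitely many $i$, since then $P'\subset\{h\geq0\}$. If instead $T_i$ is disjoint from $M_i$, the component of $M_i\cap B_{\rho_i}$ containing $0$ lies on one side of $T_i$. By (W1) and (W2), any limit of these components contains $P$. So $P$ lies on one side of $P'$, and the two are parallel.

Thus, for large $i$, the part of $T_i$ over $D_{10}$ is a $\kappa_0$-Lipschitz graph. By (b), the points $p_i$ and $q_i$ are not strictly on the same side of it. The rest of the argument is symmetric in these two points, so assume that $q_i$ lies on or above $T_i$ and $p_i$ lies on or below it. Lemma~\ref{lem:below}, applied to $M_i\cup M_i'$ at $q_i$ with $r=2$, shows that $p_i\in T_i$. By (a) we have $T_i\subset M_i$, so $q_i$ lies strictly above $T_i$. Then $M_i$ has a point vertically below $q_i$, which is impossible because $q_i$ is supported.
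\end{proof}

\begin{lem}\label{lem:contact}
Let $\Sigma_i$ be properly embedded in an open set $U$ and converge to a set $Z$ with $P\cap U\subset Z\subset\{h\geq0\}$. Let $Y\subset P$ be a compact set whose closed $2\rho$-neighborhood lies in $U$. Then for large $i$ there are numbers $\kappa_i\to0$ and points $p_i(\xi)\in\Sigma_i$, converging to $\xi$ uniformly for $\xi\in Y$, with the following property. The point $p=p_i(\xi)$ is $\kappa_i$-supported in $\Sigma_i\cap B_\rho(p)$, and it lies on the boundary of an open ball of radius $\rho$ that is disjoint from $\Sigma_i\cap B_\rho(p)$.
\end{lem}

\begin{proof}
Choose $\eps_i\downarrow0$ so that, for all $\xi\in Y$, we have $\dist(\xi,\Sigma_i)\leq\eps_i$ and $h\geq-\eps_i$ on $\Sigma_i\cap\overline B_{2\rho}(\xi)$. Let $p$ minimize
\begin{align*}
 f=h+\sqrt{\eps_i}\,|y-\xi|^2
\end{align*}
on this compact set. Then $f(p)\leq2\eps_i$, so $|h(p)|\leq2\eps_i$ and $|\pi p-\xi|^2\leq3\sqrt{\eps_i}$. The convex region $\{f<f(p)\}$ is disjoint from $\Sigma_i\cap B_\rho(p)$. Its boundary has principal curvatures at most $2\sqrt{\eps_i}$, and has slope at most $4\rho\sqrt{\eps_i}$ over $D_{2\rho}(\xi)$. Both assertions follow.
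\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:estimate}]
(i) We show that $\sigma(p)\geq c_1r$ for some $c_1>0$. Suppose not. After rigid motions and rescaling there is a sequence $\Sigma_i$ with $p=0$, $\sigma(0)=1$ and $r_i\to\infty$, in which the empty ball is centered at $-r_ie_{n+1}$. Then
\begin{align}\label{eq:paraboloid}
 h\geq-|y|^2/r_i\qquad\text{on }\Sigma_i.
\end{align}
By (W1) and (W2), a subsequence converges to a set $Z$ with $P\subset Z\subset\{h\geq0\}$.

Let $G_i$ be the patch of scale $1$ at $0$. By \eqref{eq:paraboloid} and the Harnack inequality, $G_i$ converges to $P$ in $C^1$ over $D_{a/2}$. Put $\beta=a/6$. For large $i$, Lemma~\ref{lem:below} shows that no point of $\Sigma_i\cap B_{4\beta}$ over $D_\beta$ lies strictly below $G_i$.

Apply Lemma~\ref{lem:contact} with $U=B_{20}$, $Y=Q$ and $\rho=1$. Subdivide $Q$ into cubes of side $\eta_i$, where $\eta_i\to0$ so slowly that the points $p_\xi=p_i(\xi)$ satisfy $|p_\xi-\xi|\leq\eta_i$. For adjacent vertices we have $|p_\xi-p_{\xi'}|\leq3\eta_i$, so Lemma~\ref{lem:connect} gives
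\begin{align*}
 p_{\xi'}\in(\Sigma_i)_{p_\xi,3L\eta_i}.
\end{align*}
Thus the $p_\xi$ form a net of size $3L\eta_i$. If $\xi\in D_{\beta/2}$, then $p_\xi$ is not strictly below $G_i$, by the previous paragraph. It is not strictly above $G_i$ either, since it is supported. So $p_\xi\in G_i$. Proposition~\ref{prop:extend} now gives $\sigma(0)\geq2$ for large $i$, a contradiction.

(ii) Take $r=1$. It is enough to consider a sequence $\Sigma_i$ with $\dist(0,\Sigma_i)\to0$, and to show that the conclusion holds along a subsequence with $C=4/c_1$. By (W1) and (W2) we may assume that $\Sigma_i$ converges to a set containing $P\cap B_2$. Apply Lemma~\ref{lem:contact} with $U=B_2$, $Y=\overline D_1$ and $\rho=1/4$. By part (i), $\sigma(p_i(\xi))\geq s:=c_1/4$.

The patch of scale $s$ at $p_i(\xi)$ is a nonnegative minimal graph whose height at the center tends to $0$. Over the disk of radius $as/2$ its height and slope therefore tend to $0$, uniformly in $\xi$. By Lemma~\ref{lem:below}, over $D_{as/6}(\pi p_i(\xi))$ this patch consists of the lowest points of $\Sigma_i$. For large $i$ these disks cover $\overline D_1$, and the conclusion follows.
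\end{proof}

\section{Proof of Theorem~\ref{thm:half}}
\begin{lem}\label{lem:end}
Let $\Sigma$ be minimal, properly embedded in $\bR^{n+1}$ and $\Lambda$-acyclic at infinity. Let $E\subset\Sigma$ be a closed, connected, unbounded domain with compact boundary, and suppose that $E\subset\{h\geq0\}$. Then $E$ contains the graph of a function $u$ on the exterior of a disk in $P$, with $|Du|\leq1$.
\end{lem}

\begin{proof}
Let $R_i\to\infty$ and let $Z$ be a subsequential limit of $R_i^{-1}E$. Then $Z$ contains $0$, meets every sphere centered at $0$, and is an $(n,0)$-set in $\bR^{n+1}\setminus\{0\}$. We claim that it is an $(n,0)$-set in $\bR^{n+1}$.

Suppose that $f|_Z$ has a local maximum at $0$ and $\tr_nD^2f(0)>0$. After subtracting $|x|^4$ from $f$, we may assume that $0$ is the unique maximum point on $Z\cap\overline B_\delta$ and that $\tr_nD^2f>0$ on $\overline B_\delta$. Since $0$ is not isolated in $Z$, for small $t>0$ the function $f-t|x|^{2-n}$ has a local maximum on $Z$ at a point of $B_\delta\setminus\{0\}$. The Hessian of $-|x|^{2-n}$ has nonnegative trace on every $n$-plane. This contradicts the $(n,0)$ property away from $0$, and the claim follows.

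By (W2) we get $P\subset Z$. As the sequence $R_i$ was arbitrary,
\begin{align*}
 \dist(y,E)=o(|y|)\qquad\text{as }y\to\infty\text{ in }P.
\end{align*}
For large $|y|$, the set $E\cap B_{|y|/2}(y)$ is a union of components of $\Sigma\cap B_{|y|/2}(y)$, so it is $\Lambda$-acyclic in this ball. Theorem~\ref{thm:estimate}(ii) shows that the lowest points of $E$ over $D_{|y|/4}(y)$ form a smooth graph with slope at most $1$. These graphs agree on overlaps, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Suppose first that $\Sigma$ is disjoint from a properly embedded minimal hypersurface $\Sigma'$. After rescaling, there are points $p\in\Sigma\cap\overline B_1$ and $q\in\Sigma'\cap\overline B_1$. Apply Lemma~\ref{lem:separate} to the components of $\Sigma\cap B_i$ and $\Sigma'\cap B_i$ through $p$ and $q$. By (a), each compact connected subset of $\Sigma$ containing $p$ lies weakly on one side of $T_i$ for large $i$. By (c), $\Sigma$ lies in a half-space. So in all cases some end of $\Sigma$ lies in a half-space.

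If $\Sigma$ has $k$ ends or more, then compact cross-sections of $k-1$ of them are linearly independent in $H_{n-1}(\Sigma)$. Hence $\Sigma$ has at most $b+1$ ends. Represent them by disjoint closed connected domains $E_1,\dots,E_k$, each with compact boundary and with one end. We may assume that $E_1\subset\{h\geq0\}$.

By Lemma~\ref{lem:end}, $E_1$ contains an exterior graph with bounded slope. This graph is unbounded and has compact boundary, so it is all of $E_1$ outside a compact set. An exterior minimal graph with bounded slope is regular at infinity \cite[Proposition~3]{Sc}. For $n\geq3$ this means that it is asymptotic to a hyperplane, with $|A|=O(|x|^{-n})$. The hyperplane is horizontal because $E_1\subset\{h\geq0\}$.

Outside a large ball, $E_1$ separates space into an upper and a lower region. Each other end eventually lies in one of them, so it too lies in a half-space. The same argument shows that it is regular at infinity. Therefore $\int_\Sigma|A_\Sigma|^n<\infty$.

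If $\Sigma$ has one end, its density at infinity is one, and it is a hyperplane by the monotonicity formula. This covers the case $b=0$. If $b=1$, then $\Sigma$ is not a hyperplane, so it has exactly two ends. Both are regular at infinity, and $\Sigma$ is a catenoid by Schoen's theorem \cite[Theorem~3]{Sc}.
\end{proof}

\end{document}
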